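# Nearly logarithmic hardness for cost-distance, priority Steiner trees and bounded-diameter spanning trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cost-Distance (single-sink non-uniform buy-at-bulk) and Priority Steiner Tree have $O(\log n)$-approximations, while the best hardness, from 2005, is $\Omega(\log\log n)$. We prove that both are hard to approximate within $\log n/(\log\log n)^{2+o(1)}$, even in quasi-polynomial time, unless NP has subexponential-time algorithms. For Priority Steiner Tree we give a matching quasi-polynomial-time algorithm. The same hardness holds for bounded-diameter spanning trees when the diameter bound may be violated by any polylogarithmic factor. For larger violations we determine the optimal cost ratio up to a constant. The reductions build on the tensoring argument of Carlson, Makarychev and Mosenzon for shortest paths with vector costs.

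## 1. Introduction

Input graphs are undirected, with $n$ vertices and nonnegative edge costs $c$. We write $\log$ for $\log_2$. Quasi-polynomial means $2^{(\log n)^{O(1)}}$, and all algorithms are deterministic.

### 1.1 The problems and previous results

**Cost-Distance (CD).** Edges also have lengths, and we are given a root $r$ and terminals with demands. We seek a subgraph $F$ minimizing
$$c(F)+\sum_y \mathrm{dem}(y)\,\mathrm{dist}_F(y,r).$$
Meyerson, Munagala and Plotkin [18] gave an $O(\log n)$-approximation.

**Priority Steiner Tree (PST).** Edges and terminals have levels in $\{1,\dots,k\}$. An edge is *allowed* for a terminal if its level is at most the terminal's level. We seek a cheapest subgraph that joins every terminal to the root $r$ by edges allowed for that terminal. Charikar, Naor and Schieber [6] gave ratios $O(\log n)$ and $k\rho_{\rm ST}$, where $\rho_{\rm ST}\le1.39$ is the ratio for Steiner tree [4]. See also [8].

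For both problems, Chuzhoy, Gupta, Naor and Sinha [7] proved $\Omega(\log\log n)$ hardness unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$. For multicommodity non-uniform buy-at-bulk, which generalizes CD, Andrews [1] proved $\log^{1/2-\varepsilon}n$ hardness. The recent $O((\log n/\log\log n)^2)$-approximation of Gholami and Hajiaghayi [12] still lists these as the known hardness bounds for edge costs.

**Bounded-Diameter Spanning Tree (BDST).** Given $\Delta$, we seek a cheapest spanning tree in which every path has at most $\Delta$ edges. An $(\alpha,\beta)$-approximation returns a spanning tree of cost at most $\alpha\,\mathrm{OPT}$ and diameter at most $\beta\Delta$. We call $\beta$ the *slack*.

Marathe et al. [17] achieved $(O(\log n),O(\log n))$. Kapoor and Sarwat [16] achieved $(O(\log n/\log p),\,O(p\log n/\log p))$ for any $2\le p<n$. The published lower bounds we know need very small slack: $\Omega(\log n)$ for $\beta=1$ [3], and $\log^{2-\varepsilon}n$ for the rooted version with $\beta<2$ [15].

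### 1.2 New results

**Theorem 1.** Assume $\mathrm{NP}\not\subseteq\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$. For an absolute constant $C_0$, let
$$\alpha(n)=\frac{\log n}{(\log\log n)^2(\log\log\log n)^{C_0}}.$$
No quasi-polynomial-time algorithm approximates CD or PST within $\alpha(n)$. None is an $(\alpha(n),\,2^{(\log\log n)^2})$-approximation for BDST.

**Theorem 2.**

(a) For fixed $k\ge2$ and $\varepsilon>0$, PST with $k$ levels is NP-hard to approximate within $k-\varepsilon$.

(b) Fix $\delta\in(0,1)$ and let $\alpha=(\log n)^{1-\delta}/100$. Unless NP has quasi-polynomial-time algorithms, no such algorithm approximates CD or PST within $\alpha$, or is an $(\alpha,\,2^{(\log n)^\delta})$-approximation for BDST.

(c) For fixed $0<\delta\le1/100$, a $(1/(100\delta),\,n^\delta)$-approximation for BDST is NP-hard.

The hard instances have costs and lengths in $\{0,1\}$ and unit demands. Part (a) is tight up to the factor $1.39$. The BDST bounds in (b) and (c) are tight up to an absolute constant, by [16] with $p\approx\sqrt\beta$. Part (b) also raises the hardness of multicommodity non-uniform buy-at-bulk from $\log^{1/2-\varepsilon}n$ to $\log^{1-\varepsilon}n$.

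**Theorem 3.** PST has an $O\!\left(\frac{\log n\,\log\log\log n}{(\log\log n)^2}\right)$-approximation in time $n^{O(\log^4n)}$. For each fixed $\delta>0$, it has an $O_\delta(\log\log n)$-approximation in time $2^{O(n^\delta)}$.

Under the assumption of Theorem 1, the best quasi-polynomial-time ratio for PST is therefore $\log n/(\log\log n)^{2\pm o(1)}$. The second part of Theorem 3 shows that our reductions must be superpolynomial: under the same assumption, no polynomial-time gap reduction to PST can beat the $\Omega(\log\log n)$ bound of [7].

For CD, and for polynomial-time algorithms for PST, a factor $(\log\log n)^{2+o(1)}$ remains between the upper and lower bounds.

### 1.3 The idea

Carlson, Makarychev and Mosenzon [5] encode Label Cover as a series-parallel graph with 0/1 cost vectors and take its tensor power. Their key observation is that, in a no-instance, any $N$ paths through the gadget load the coordinates with fluctuations of order $\sqrt N$, as random paths would. They follow the upward fluctuations through the tensor power to find one overloaded coordinate.

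We treat coordinates as edge colours and follow the *downward* fluctuations of a *random* colour. The number of bought copies of that colour behaves like a critical branching process, and so it tends to die out. Our terminals force the solution to restart it again and again. Each round of restarts costs about as much as the whole optimum of a yes-instance. Such processes were studied by Foster [10], and recursive composition was used for hardness by Halperin and Krauthgamer [14].

In an undirected graph, the edges that attach terminals also create shortcuts. We control these by inserting long paths as additional tensor factors.

## 2. The gadget

A *$q$-CSP* $\Phi$ consists of variables over an alphabet $\Sigma$ and $M$ constraints, each on $q$ variables. Its value is the largest fraction of constraints that one assignment satisfies. We use two reductions from 3SAT formulas of size $m$. Both map satisfiable formulas to satisfiable CSPs.

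- **(R)** (PCP theorem and parallel repetition [2, 19].) For $0<\varepsilon\le1/2$, one obtains a 2-CSP of value at most $\varepsilon$ from an unsatisfiable formula. The running time, $M$ and $|\Sigma|$ are at most $m^{O(\log(1/\varepsilon))}$.
- **(DHK)** (Dinur, Harsha and Kindler [9], Main Theorem.) For a constant $c_1\ge1$ and $q=\lceil(\log\log m)^{c_1}\rceil$, one obtains a $q$-CSP of value at most $m^{-\Omega(1)}$ from an unsatisfiable formula. Here $M,|\Sigma|\le m^{O(1)}$, and the satisfying tuples can be listed in time $m^{O(q)}$.

By adding dummy variables and unused symbols, we may assume that each constraint has exactly $q$ distinct variables and that $\Sigma$ is a nonzero vector space over $\mathbb F_2$. We delete unused variables. We also assume that every constraint has a satisfying tuple, since otherwise the formula is unsatisfiable.

Given an integer $T\ge1$, call $\Phi$ *far* if its value is at most $1/(2T^q)$.

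A *network* is a graph with two poles, a source and a sink, whose edges are coloured from a finite palette. A *route* is a simple path between the poles. It is *rainbow* if it uses each colour exactly once. A network is *balanced* if the number of edges of every route equals the size of the palette. Write $x_+=\max(x,0)$.

**Lemma 4.** From $\Phi$ one can construct a balanced network $D$, with palette $Z$ and $S\le2Mq|\Sigma|^{q+1}$ edges, in which every colour occurs and the following hold.

1. If $\Phi$ is satisfiable, then $D$ has a rainbow route.
2. Suppose $\Phi$ is far. Take any $N\le T$ routes, with repetition allowed, and let $X(z)$ be the total number of times they use colour $z$. Then
$$\mathbb E_{z\in Z}\big[(N-X(z))_+^2\big]\ge \frac{N}{16q}.$$

*Proof.* The colours are the triples $(C,j,f)$, where $C$ is a constraint, $j\in[q]$, and $f:\Sigma\to\mathbb F_2$ is affine. Thus $|Z|=2Mq|\Sigma|$.

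The network $D$ is a series composition of blocks, one for each variable and one for each constraint. Each block is a parallel composition of paths, called branches.

- The block of a variable $v$ has a branch for each $a\in\Sigma$. This branch has one edge of each colour $(C,j,f)$ such that $v$ is the $j$-th variable of $C$ and $f(a)=0$.
- The block of a constraint $C$ has a branch for each satisfying tuple $(a_1,\dots,a_q)$. This branch has one edge of each colour $(C,j,f)$ such that $f(a_j)=1$.

A route chooses one branch in every block. Exactly half of the affine functions vanish at any given point, so every route has $|Z|$ edges. Each block has at most $|\Sigma|^q$ branches, which gives the bound on $S$. A colour with $f\equiv1$ occurs in a constraint block, and every other colour occurs in a variable block. The branches chosen by a satisfying assignment form a rainbow route.

For part 2, we may assume $N\ge1$. Let the *list* of a variable be the set of values that the $N$ routes choose in its block. Call a constraint *bad* if none of its satisfying tuples lies in the product of its variables' lists.

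Assign each variable an independent uniform value from its list. This satisfies each constraint that is not bad with probability at least $N^{-q}$. Since $\Phi$ is far, at least half of the constraints are bad.

Fix $C$ and $j$. Let $\mu(a)$ count the routes that choose $a$ in the block of the $j$-th variable of $C$. Let $\mu'(a)$ count the routes whose tuple in the block of $C$ has $j$-th entry $a$. Then
$$X(C,j,f)-N=\tfrac12\sum_a(\mu(a)-\mu'(a))(-1)^{f(a)}.$$
For uniform $f$, the signs $(-1)^{f(a)}$ are orthonormal. Replacing $f$ by $f+1$ negates the sum. Therefore
$$\mathbb E_f\big[(N-X(C,j,f))_+^2\big]=\tfrac18\sum_a(\mu(a)-\mu'(a))^2\ \ge\ \tfrac18\sum_{a:\,\mu(a)=0}\mu'(a).$$
If $C$ is bad, each of its $N$ chosen tuples has an entry outside the corresponding list. The right-hand side then sums over $j$ to at least $N/8$. Averaging over $j$ and $C$ proves part 2. ∎

## 3. Tensoring and the growth lemma

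Orient the edges of our networks from source to sink, solely for the following definition. The product $A\otimes A'$ replaces every edge of $A$ by a copy of $A'$. The copy of edge $e'$ inside edge $e$ is coloured by the pair of colours of $e$ and $e'$. Products of balanced networks are balanced, and products of rainbow routes are rainbow.

Fix integers $k,t\ge1$ and $B\ge2$, and put
$$T=kt,\qquad \Lambda=1+32q(1+\ln T).$$
Let $\Pi$ be a path whose $B$ edges are coloured $1,\dots,B$ in order. Define
$$G=(D^{\otimes t}\otimes\Pi)^{\otimes k}=A_1\otimes\cdots\otimes A_L,\qquad L=k(t+1).$$
The factors form $k$ *rounds*. Round $j$ ends with the factor $A_{i_j}=\Pi$, where $i_j=j(t+1)$. The network $G$ has $W=(|Z|^tB)^k$ colours and $E=(S^tB)^k\ge W$ edges.

A *cell of depth $i$* is the copy of $A_{i+1}\otimes\cdots\otimes A_L$ that replaced an edge of $A_1\otimes\cdots\otimes A_i$. It inherits the colour of that edge, which is a word of length $i$. The only cell of depth 0 is $G$, and the cells of depth $L$ are the edges.

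The *interior* vertices of a cell are those other than its poles. An interior vertex of a depth-$i$ cell belongs to no other depth-$i$ cell, and it is not a vertex of $A_1\otimes\cdots\otimes A_i$.

Let $F\subseteq E(G)$. A cell is *crossed* if $F$ contains a route of that cell. Let $N(w)$ be the number of crossed cells of colour $w$. Let $N_i=N(w)$ for a uniformly random colour $w$ of depth $i$, and put
$$a_i=\Pr[N_i\ge1].$$
A rainbow route has only $W$ edges and achieves $a_i=1$ at every depth. In a no-instance, by contrast, each round must be paid for separately.

**Lemma 5 (growth).** If $\Phi$ is far, then every $F\subseteq E(G)$ satisfies
$$\sum_{j=1}^k a_{i_j}\le\Big(1+\frac\Lambda t\Big)\frac{|F|}{W}.$$

*Proof.* Put $m_i=\mathbb E N_i$ and $\rho=m_L=|F|/W$.

Fix a colour $w$ of depth $i<L$. In each crossed cell of colour $w$, choose one route contained in $F$. It projects to a route of $A_{i+1}$, each of whose edges corresponds to a crossed cell of depth $i+1$. Let $X_w(z)$ count the uses of colour $z$ by these $N(w)$ projected routes. Since $A_{i+1}$ is balanced,
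$$N(wz)\ge X_w(z),\qquad \mathbb E_zX_w(z)=N(w).\tag{1}$$

*Step 1: restarting a colour raises the mean.* By (1),
$$m_{i+1}-m_i=\mathbb E_{w,z}[N(wz)-X_w(z)].$$
The integrand is nonnegative, and it is at least 1 when $N(w)=0$ and $N(wz)\ge1$. Hence
$$m_{i+1}-m_i\ge\max(0,\ a_{i+1}-a_i).\tag{2}$$
In particular, $m_i\le\rho$ for all $i$.

*Step 2: few colours survive on average.* Define $\psi(x)=x\ln x$ on $[0,T]$, with $\psi(0)=0$, and $\psi(x)=(1+\ln T)x-T$ for $x\ge T$. This function is convex. On the nonnegative integers it is nondecreasing and satisfies $0\le\psi(x)\le(1+\ln T)x$.

For $1\le N\le T$ we have $\psi''\ge1/N$ on $(0,N)$. So, for all $x\ge0$,
$$\psi(x)\ge\psi(N)+\psi'(N)(x-N)+\frac{(N-x)_+^2}{2N}.\tag{3}$$

By (1), monotonicity and Jensen's inequality,
$$\mathbb E_z\psi(N(wz))\ge\mathbb E_z\psi(X_w(z))\ge\psi(N(w)).$$
If $A_{i+1}=D$ and $1\le N(w)\le T$, then (3) and Lemma 4 improve the last bound by $1/(32q)$. Markov's inequality gives $\Pr[1\le N_i\le T]\ge a_i-\rho/T$.

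Let $I=\{i:A_{i+1}=D\}$, so that $|I|=T$. Summing over all depths gives
$$(1+\ln T)\rho\ \ge\ \mathbb E\psi(N_L)\ \ge\ \frac1{32q}\sum_{i\in I}\Big(a_i-\frac\rho T\Big).$$
Rearranging,
$$\sum_{i\in I}a_i\le\Lambda\rho.\tag{4}$$

*Step 3.* The set $I$ consists of the intervals $i_{j-1}\le i<i_{j-1}+t$ for $j\in[k]$. For $i$ in the $j$-th interval, (2) gives
$$a_{i_j}\le a_i+m_{i_j}-m_i\le a_i+m_{i_j}-m_{i_{j-1}}.$$
Average over these $t$ values of $i$ and sum over $j$. By (4), $\sum_ja_{i_j}\le\Lambda\rho/t+\rho$. ∎

## 4. The network design instances

The root $r$ is the source of $G$. Edges of $G$ are *paid* and cost 1. All added edges are *free* and cost 0.

Call a cell of depth $i_j-1$ a *round-$j$ chain*. A chain of colour $u$ consists of $B$ cells in series, with colours $(u,1),\dots,(u,B)$. Their poles are its *joints*, numbered $0,\dots,B$.

**The priority instance.** Paid edges have level 1. For each round $j$, each colour $u$ of a round-$j$ chain, and each $1\le b\le B-1$, add a terminal $y_{u,b}$ of level $j$. Join it by free edges of level $j$ to joint $b$ of every chain of colour $u$.

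**The hub instance.** Paid edges have length 0. For each of the $W$ colours $w$ of $G$, add a *hub* $y_w$. Join it by free edges of length 1 to both ends of every edge of colour $w$.

If $\Phi$ is satisfiable, take a rainbow route of $G$ together with all free edges. This costs $W$. The route crosses a chain of every colour, so the solution is feasible for the priority instance. In the hub instance, it puts every hub at distance 1 from $r$.

For soundness, fix a set $F$ of paid edges, and assume without loss of generality that all free edges are bought. Fix a round $j$ and a colour $u$ of a round-$j$ chain. Call $b\in[B]$ *blocked* if no cell of colour $(u,b)$ is crossed.

**Lemma 6.**

1. If $F$ is feasible for the priority instance, then at most one $b$ is blocked.
2. In the hub instance, let $\ell\ge1$. There are at most $\ell+1$ blocked indices $b$ for which some hub with prefix $(u,b)$ is within distance $\ell$ of $r$.

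*Proof.* We give some vertices a *position*.

- For $1\le b\le B-1$, joint $b$ of each chain of colour $u$ has position $b$. So does the terminal $y_{u,b}$.
- Interior vertices of cells of colour $(u,b)$ have position $b-\frac12$. So do hubs with prefix $(u,b)$.

Take a simple path in the solution that leads to $r$, either from some $y_{u,b}$ along allowed edges or from a hub with prefix $u$. Cut it at its first vertex without a position. Such a vertex exists because $r$ has no position.

The cut path cannot leave the positioned vertices through a terminal or a hub. In the priority instance, free edges of level greater than $j$ are not allowed. Those of level less than $j$ touch no interior vertex of a round-$j$ chain. Those of level $j$ that touch the interior of a chain of colour $u$ lead to terminals $y_{u,b'}$. In the hub instance, an interior vertex of such a chain is adjacent only to hubs with prefix $u$.

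So the last vertex is a pole of a chain of colour $u$. It is entered from a cell or hub with prefix $(u,1)$ or $(u,B)$. Give it position 0 or $B$ accordingly. Every edge of the cut path now has both end positions in some interval $[b-1,b]$.

Suppose $[b-1,b]$ lies between the first and last positions of the path. Then some subpath joins positions $b-1$ and $b$ and has all its inner vertices at position $b-\frac12$. This subpath uses no free edge of the priority instance, because such an edge joins two vertices at the same integer position. If it contains no hub, it consists of paid edges and is a route of a single cell of colour $(u,b)$. We conclude:

> Each blocked $b$ with $[b-1,b]$ between the two end positions accounts for a distinct inner hub of the path.

For part 1, suppose $b<b'$ are both blocked. The path from $y_{u,b}$ runs from position $b$ to position 0 or $B$. It therefore spans $[b-1,b]$ or $[b'-1,b']$. This is impossible, since the priority instance has no hubs.

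For part 2, a path of length at most $\ell$ from a hub has at most $\eta=\lfloor(\ell-1)/2\rfloor$ inner hubs. If the hub has prefix $(u,b)$, then at most $\eta$ blocked indices are smaller than $b$, or at most $\eta$ are larger. A blocked $b$ of this kind is thus among the $\eta+1$ smallest or the $\eta+1$ largest blocked indices. Finally, $2\eta+2\le\ell+1$. ∎

Now let $\Phi$ be far. In the priority instance, Lemma 6 gives $a_{i_j}\ge1-1/B$ for every $j$. By Lemma 5,
$$\mathrm{OPT}\ \ge\ \frac{k(1-1/B)}{1+\Lambda/t}\,W.\tag{5}$$

In the hub instance, suppose that a fraction $\theta$ of the hubs are within distance $\ell$ of $r$. All colours of depth $i_j$ are prefixes of equally many hubs, so Lemma 6 gives $\theta\le a_{i_j}+(\ell+1)/B$. By Lemma 5,
$$|F|\ \ge\ \frac{k\,(\theta-(\ell+1)/B)}{1+\Lambda/t}\,W.\tag{6}$$

**Proposition 7.** Suppose $t\ge\Lambda$ and $B\ge4(k+1)$. Each of the following distinguishes satisfiable $\Phi$ from far $\Phi$:

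- an approximation of CD or PST with ratio less than $k/16$;
- an $(\alpha,\beta)$-approximation of BDST with $\alpha<k/4$ and $\beta\le B/16$.

The instances have at most $E^3$ vertices and can be built in time polynomial in $E$.

*Proof.* For PST, the optimum is at most $W$ in the satisfiable case and at least $kW/4$ in the far case, by (5).

For CD, use the hub instance with unit demand at each hub. In the satisfiable case the optimum is at most $2W$. In the far case, if more than half of the hubs are farther than $k$ from $r$, the objective is at least $kW/2$. Otherwise (6), with $\theta\ge1/2$ and $\ell=k$, gives $|F|\ge kW/8$.

For BDST, replace each free edge of the hub instance by a path of $W$ free edges, and set $\Delta=6W$. Distances now count edges.

In the satisfiable case, take a rainbow route and all free edges. Every hub is within $2W$ edges of $r$, and every vertex is within $W$ edges of a hub. A breadth-first search tree from $r$ therefore has diameter at most $6W$ and cost at most $W$.

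In the far case, take a spanning tree of diameter at most $(B/16)\Delta$. Each hub-to-root path traverses at most $3B/8$ subdivided edges. Applying (6) with $\theta=1$ and $\ell=3B/8$ shows that the tree costs at least $kW/4$.

Each instance has at most $2E^2+1\le E^3$ vertices. ∎

## 5. Proofs of Theorems 1 and 2

**Theorem 2(a).** Let $q=2$, so that $\Lambda=O(\log(kt))$. Choose constants $t$ and $B$ large enough that the coefficient of $W$ in (5) exceeds $k-\varepsilon$. Apply (R) with soundness $1/(2T^2)$. The priority instance has $k$ levels and polynomial size. ∎

**Theorem 2(c).** Let $q=2$ and $k=\lceil1/(8\delta)\rceil$, and choose a constant $t\ge\Lambda$. Apply (R) with soundness $1/(2T^2)$, and let $B=\max(S^t,m)$. The reduction is polynomial, and $n\le B^{6k}$. Since $6k\delta\le0.81$, we have $n^\delta\le B/16$ for large $m$. Also $k/4>1/(100\delta)$, so Proposition 7 applies. ∎

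**Parameters for the remaining claims.** Given a large $\nu$, put $t=\lceil40q\ln\nu\rceil$. Choose an integer $\lambda$ with $t\log S\le\lambda=o(\nu)$, and set
$$B=2^\lambda,\qquad k=\lfloor\nu/(6\lambda)\rfloor.$$
For large $\nu$ we then have
$$T\le\nu,\qquad \Lambda\le t,\qquad B\ge2^t\ge4(k+1),\qquad \log n\le3k(t\log S+\lambda)\le\nu.$$

Suppose unsatisfiable formulas give CSPs of value at most $1/(2\nu^q)$. By Proposition 7, an approximation with
$$\text{ratio at most }\ \frac{\nu}{100\lambda}\quad\text{and, for BDST, slack at most }\ 2^{\lambda-4}\tag{7}$$
decides 3SAT. If the approximation is quasi-polynomial, the total time is $2^{\nu^{O(1)}}$. The ratios and slacks in our theorems are eventually increasing in $n$, so it suffices to check (7) at $n=2^\nu$.

**Theorem 2(b).** Take $q=2$ and $\nu=(\log m)^{2/\delta}$, and apply (R) with soundness $1/(2\nu^2)$. Then
$$t\log S=O(\log m\,\log^2\nu)=o(\nu^\delta).$$
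So we may take $\lambda=\lceil\nu^\delta\rceil+4$. The slack $2^{\lambda-4}$ is at least $2^{\nu^\delta}$. For the ratio we use Proposition 7 directly: $k/16=(1-o(1))\nu^{1-\delta}/96$, which exceeds $\nu^{1-\delta}/100$. The total time is quasi-polynomial in $m$. ∎

**Theorem 1.** Apply (DHK) and take $\nu=m^{1/q^2}$. Then $\nu^q=m^{o(1)}$, so the soundness requirement holds.

We have $\log S=O(q\log m)=O(q^3\log\nu)$, and hence $t\log S=O(q^4\log^2\nu)$. Take $\lambda=\lceil q^5\log^2\nu\rceil$. Since $\log\log\nu\sim\log\log m$, we have $q\le(\log\log\nu)^{c_1+1}$. For a suitable constant $C_0$, it follows that
$$\frac{\nu}{100\lambda}\ge\alpha(2^\nu),\qquad 2^{\lambda-4}\ge2^{\log^2\nu}.$$
So (7) holds, and 3SAT is decided in time $2^{\nu^{O(1)}}=2^{m^{o(1)}}$. This contradicts the assumption. ∎

## 6. The matching algorithm: proof of Theorem 3

The algorithm combines Zelikovsky's relative greedy method [20], a tree of recursive decompositions in the style of Grandoni, Laekhanukit and Li [13], and the rounding of Garg, Konjevod and Ravi [11].

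The second factor of $\log\log n$ comes from weighting terminals by depth. A single rounding covers a terminal at decomposition depth $i$ with probability $\Omega(1/i)$, for all $i$ at once. These probabilities add up to a harmonic sum.

Notation in this section is independent of the earlier sections. Running times omit a factor polynomial in the input length.

### 6.1 Penalties

We may assume there are at most $n$ levels, by rounding each edge level up to the next terminal level and deleting edges allowed for no terminal. Order the terminals by nondecreasing level, counting $r$ as the first terminal.

An edge set *covers* a terminal $y\ne r$ if it contains a path, allowed for $y$, from $y$ to an earlier terminal. By induction along the order, a set that covers every $y\ne r$ is feasible. Let $\pi_y$ be the cost of a cheapest path covering $y$. Write $\pi(R)=\sum_{y\in R}\pi_y$, and let $\pi_{\rm all}$ be the sum over all $y\ne r$.

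Fix an optimal solution $Q_0$. We may take it to be a tree, because deleting an edge of largest level from a cycle preserves feasibility. The path in $Q_0$ between two terminals lies in the union of their root paths, so it is allowed for the later one.

As in [6], an Euler tour of $Q_0$ shows that among $r$ and any $j$ other terminals, some two are joined by a path in $Q_0$ of cost at most $2\,\mathrm{OPT}/j$. So the $j$-th largest $\pi_y$ is at most $2\,\mathrm{OPT}/j$, and
$$\mathrm{OPT}\le\pi_{\rm all}\le2(1+\ln n)\,\mathrm{OPT}.\tag{8}$$

Fix integers $s,h\ge2$ with $s^h\ge n$, and put
$$g=3s,\qquad H=\sum_{j=1}^h\frac1{2j+1},\qquad \kappa=\frac{5h}{H}=\Theta\Big(\frac h{\log h}\Big).$$

**Lemma 8.** Let $R$ be a set of non-root terminals with $\pi(R)>0$, let $\Gamma\ge\mathrm{OPT}$, and put $\tau=\pi(R)/(\kappa\Gamma)$. In time $n^{O(s^2h^2)}$ one can find an edge set $F$ that covers a set $R'\subseteq R$ with $\pi(R')>\tau\,c(F)$.

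Sections 6.2–6.4 prove this lemma.

### 6.2 A linear program

A *state* is a pair $(v,j)$ of a vertex and a level. For each edge $e=vv'$, in each direction, and each level $j$, create an arc of cost $c(e)$:
$$(v,j)\to\big(v',\max(j,\mathrm{level}(e))\big).$$
A state $(y,j)$ *serves* the terminal $y$ if $j\le\mathrm{level}(y)$.

Fix a terminal $u$, possibly $r$, and let $R_u$ be the set of terminals in $R$ that are later than $u$. If a set of arcs leads from $(u,1)$ to a state serving $y\in R_u$, then the underlying edges cover $y$.

A *task* is a pair $(\sigma,U)$, where $\sigma$ is a state and $U$ is a set of at most $gh$ states. It asks that all of $U$ be reachable from $\sigma$. A *plan* for this task is one of the following.

- An *arc plan* is an arc $\sigma\to\sigma'$ with $U\subseteq\{\sigma,\sigma'\}$.
- A *split plan* is a possibly empty list of at most $g$ tasks $(\sigma_i,U_i)$ such that $\sigma_i\in\{\sigma\}\cup U_1\cup\dots\cup U_{i-1}$ for each $i$, and $U\subseteq\{\sigma\}\cup\bigcup_iU_i$.

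Build a rooted tree $\mathcal T_u$. Its root is the task $((u,1),\emptyset)$, of generation 0. The children of a task are its plans. The children of a split plan are its tasks, which belong to the next generation. Tasks of generation $h$ receive only arc plans. The tree has $n^{O(g^2h^2)}$ nodes.

For a task node $a$ of generation $i$, let $d(a)=2i+1$. This is the number of nodes on its root path. Let $\mathcal A_y$ be the set of task nodes whose set $U$ contains a state serving $y$.

A *selection* consists of the root, one child of each selected task, and all children of each selected plan. By induction from the leaves, the selected arcs make $U$ reachable from $\sigma$ for every selected task $(\sigma,U)$. By induction from the root, they make every such $\sigma$ reachable from $(u,1)$. So a selection that meets $\mathcal A_y$ covers $y$, for each $y\in R_u$.

The program $\mathrm{LP}_u$ has nonnegative variables $x_a$ for the nodes of $\mathcal T_u$, and $f_{y,a}$ for $y\in R_u$ and $a\in\mathcal A_y$. Write $a\preceq b$ if $a$ is $b$ or a descendant of $b$. The constraints are:

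- $x_{\rm root}=1$;
- the $x$-values of the children of a task $a$ sum to $x_a$;
- each child of a plan $a$ has $x$-value $x_a$;
- $\sum_{a\in\mathcal A_y,\ a\preceq b}f_{y,a}\le x_b$ for each $y\in R_u$ and each node $b$.

The objective is to maximize
$$\frac12\sum_{y\in R_u}\pi_y\sum_{a\in\mathcal A_y}\frac{f_{y,a}}{d(a)}\ -\ \tau\sum_{\text{arc plans }a}c(a)\,x_a .$$

### 6.3 Rounding a solution of positive value

Discard the nodes with $x_a=0$. Build a random selection from the root down: each selected task $a$ independently picks its child $b$ with probability $x_b/x_a$.

Each node $a$ is then selected with probability $x_a$. Two nodes $a,a'$ with lowest common ancestor $b$ are both selected with probability at most $x_ax_{a'}/x_b$. Indeed, the probability is zero if their root paths diverge at a task, and otherwise it equals this expression.

For $y\in R_u$, define
$$Y_y=\sum_{a\in\mathcal A_y}\frac{f_{y,a}}{d(a)\,x_a}\,\mathbf 1[a\text{ selected}],\qquad\text{so that}\qquad \mathbb EY_y=\sum_{a\in\mathcal A_y}\frac{f_{y,a}}{d(a)}.$$
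To bound the second moment, order each pair so that $d(a')\ge d(a)$, and group the nodes $a'$ by their lowest common ancestor $b$ with $a$. This gives
$$\mathbb EY_y^2\le2\sum_a\frac{f_{y,a}}{d(a)^2}\sum_{b\succeq a}\frac1{x_b}\sum_{a'\preceq b}f_{y,a'}\ \le\ 2\sum_a\frac{f_{y,a}}{d(a)^2}\cdot d(a)=2\,\mathbb EY_y.$$
Hence the random variable
$$\Psi=\sum_{y\in R_u}\pi_y\Big(Y_y-\frac{Y_y^2}4\Big)-\tau\sum_{\text{selected arc plans }a}c(a)$$
has expectation at least the LP value.

The variable $\Psi$ is quadratic in the selection indicators. If we fix the choices from the root down, its conditional expectations can therefore be computed in time polynomial in $|\mathcal T_u|$. So we can deterministically find a selection with $\Psi>0$. Since $Y-Y^2/4\le\mathbf 1[Y>0]$ for $Y\ge0$, the edges of this selection satisfy Lemma 8.

### 6.4 Some $\mathrm{LP}_u$ has positive value

**Pieces.** A tree with at most $sK$ edges can be split into at most $g$ edge-disjoint subtrees with at most $K$ edges each. To see this, root the tree. While at least $K$ edges remain, take a lowest vertex with at least $K$ edges below it. Each of its branches has at most $K$ edges, so some union of its branches has between $K/2$ and $K$ edges. Remove that union. Including the remainder, this produces at most $2s+1\le g$ subtrees.

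Apply this recursively to $Q_0$. We obtain *pieces* of generations $0,\dots,h$, where the pieces of generation $i$ partition the edges of $Q_0$ and have at most $s^{h-i}$ edges each. Pieces of different generations are regarded as distinct.

A *boundary vertex* of a piece is one of its vertices that meets an edge of $Q_0$ outside the piece. Splitting a tree into at most $g$ subtrees creates at most $g-1$ shared vertices. So every piece has at most $h(g-1)$ boundary vertices.

Root $Q_0$ at $r$. The *leader* of $Q_0$ is $r$. The leader of any other piece is the earliest terminal whose parent edge lies in that piece, if there is one.

**A selection for each piece.** Let $Q$ be a piece with leader $u$. Identify $u$ with the state $(u,1)$. Identify every other vertex $v$ of $Q$ with the state $(v,j)$, where $j$ is the largest level on the path from $u$ to $v$ in $Q$.

Assign the root task of $\mathcal T_u$ to $Q$. To each proper descendant of $Q$, assign the task $(\sigma,U)$ in which $\sigma$ is its vertex nearest to $u$, and $U$ consists of its boundary vertices and its leader. Here distance is the number of edges.

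A piece of generation $h$ is a single edge and gives an arc plan. For any other piece, list its children in order of the distance from $u$ to their vertices $\sigma_i$. This list is a split plan, for two reasons.

- If $\sigma_i\ne\sigma$, then the edge entering $\sigma_i$ from the direction of $u$ lies in an earlier child. The vertex $\sigma_i$ is a boundary vertex of that child.
- Each element of $U$ is a boundary vertex or the leader of the piece. It is then a boundary vertex or the leader of some child.

We obtain a selection in $\mathcal T_u$ of cost $c(Q)$. Let $x$ be its indicator vector.

**Setting $f$.** Let $y\in R$, and let $Q_0\supseteq Q_1\supseteq\dots\supseteq Q_h$ be the pieces containing its parent edge. Let $i^*\in[1,h]$ be the first index for which $y$ is the leader of $Q_{i^*}$. It exists because $y$ is the leader of $Q_h$.

For each $i<i^*$, the leader of $Q_i$ is earlier than $y$, so the path from that leader to $y$ is allowed for $y$. In the selection for $Q_i$, the task $a$ assigned to $Q_{i^*}$ therefore lies in $\mathcal A_y$, and $d(a)=2(i^*-i)+1$. Set $f_{y,a}=1$ in the solution for $Q_i$. Doing this for all $y$, with all other $f$-values zero, gives a feasible LP solution for every piece that has a leader.

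**Averaging.** Add the objective values of these solutions over generations $0,\dots,h-1$, counting the solution for $Q_0$ exactly $h$ times. Their total cost is at most $2h\,\mathrm{OPT}$. The coefficient of $\pi_y/2$ is
$$\frac h{2i^*+1}+\sum_{j=1}^{i^*-1}\frac1{2j+1}\ \ge\ H.$$
So the sum is at least
$$\tfrac12H\,\pi(R)-2h\tau\Gamma=\big(\tfrac12-\tfrac25\big)H\,\pi(R)>0.$$
Hence some $\mathrm{LP}_u$ has positive value. Solving all of them and rounding a positive one proves Lemma 8. ∎

### 6.5 The greedy loop

If $\pi_{\rm all}=0$, the cheapest covering paths form a solution of cost zero. Otherwise, by (8), trying $O(\log\log n)$ values of the form $2^{-i}\pi_{\rm all}$ lets us assume $\mathrm{OPT}\le\Gamma\le2\,\mathrm{OPT}$. We abandon a guess if no LP has positive value, and return the cheapest solution found.

Let $R$ be the set of uncovered terminals. While $\pi(R)>\kappa\Gamma$, buy the edges given by Lemma 8. Then cover each remaining terminal by its cheapest path. Every iteration covers a new terminal, so there are at most $n$ iterations.

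An iteration that lowers $\pi(R)$ from $p$ to $p'$ costs at most
$$\kappa\Gamma\,\frac{p-p'}p\le\kappa\Gamma\min\{1,\ \ln(p/p')\}.$$
The iterations before the last therefore cost at most $\kappa\Gamma\,\big(\ln\frac{\pi_{\rm all}}{\kappa\Gamma}\big)_+$ in total. The last iteration and the final paths cost at most $\kappa\Gamma$ each. By (8), the approximation ratio is
$$O\Big(\kappa\,\log\big(2+\tfrac{\log n}{\kappa}\big)\Big).$$

For the first claim of Theorem 3, take $s=\lceil\log n\rceil$ and $h=\lceil\log n/\log s\rceil$. Then $\kappa=\Theta(\log n/(\log\log n)^2)$, the ratio is $O(\kappa\log\log\log n)$, and the time is $n^{O(\log^4n)}$.

For the second claim, assume $\delta\le1$ and take $h=\lceil3/\delta\rceil$ and $s=\lceil n^{1/h}\rceil$. Then the ratio is $O_\delta(\log\log n)$ and the time is $2^{O(n^\delta)}$. ∎
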